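\documentclass[10pt,conference,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Stationary Distributions of Infinite Jackson Networks\\ with Transient Routing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A closed Jackson network with infinitely many stations, also called a zero-range process, has a product-form stationary distribution for every admissible solution of its traffic equations. In 1982 Andjel determined all stationary distributions for recurrent routing and for nearest-neighbor routing on $\Z$. The other transient cases were left open, including simple random walk on $\Z^3$. We prove that, for bounded nondecreasing service rates, every stationary distribution is a mixture of product forms. The routing may be any random walk that generates an infinite group, or any connected doubly stochastic matrix whose positive entries are bounded away from zero. On $\Z^d$ the extremal stationary distributions are therefore exactly the homogeneous product forms, in every dimension and without conditions on symmetry, drift or moments.

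The proof confines the tokens of an arbitrary stationary network to thin layers between pairs of product-form networks. Far upstream of any station, each layer is almost conserved and travels at its own speed. This excludes oscillations of the throughput, and allows a coupling with a product-form network that slowly exchanges tokens with the outside.
\end{abstract}

\section{Introduction}

{\em Background and motivation.}
In a closed Jackson network, tokens queue at stations, receive exponential services, and move on according to a routing matrix. With finitely many stations and irreducible routing, the equilibrium is unique for each population size. It has a product form whose parameters solve the linear traffic equations \cite{Jackson,Kelly}.

The version with infinitely many stations is Spitzer's zero-range process \cite{Spitzer70}. Each solution of the traffic equations that stays below the service capacity still yields a stationary product form. The converse is much less clear, because tokens may come in from infinity and could sustain correlations or waves that no product form describes.

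For nondecreasing service rates, Andjel \cite{Andjel} found all stationary distributions when the routing chain is recurrent, and also when it is a nearest-neighbor walk on $\Z$ and the rates are bounded. On $\Z^d$ this leaves out all walks in dimension $d\geq3$, all walks with a drift in dimension two, and the transient walks on $\Z$ with longer jumps. We know of no subsequent classification for these families.

{\em Key contributions.}
We settle all these cases for bounded nondecreasing service rates. A related setting arises in the analysis of token-based load balancing by Van der Boor, Borst and Van Leeuwaarden \cite{BBL}. They treat the tokens as the population of a closed Jackson network, obtain the throughputs from the traffic equations, and enclose the system between a better and a worse product-form system by coupling. We apply similar devices to a network whose distribution is unknown. The argument has three parts.

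1) We couple the unknown network with product-form networks of all throughputs. The traffic equations for the shared tokens show that, far upstream of a given station, these networks are locally ordered.

2) We show that the layer of tokens between two nearby product-form networks satisfies a linear fluid equation up to a small error. Different layers have different speeds, and this forces the upstream throughput to be almost constant over long periods.

3) We build a product-form network with that throughput profile by means of a slow token exchange. It agrees with the unknown network on any given finite set of stations with high probability.

{\em Discussion of related work.}
Andjel \cite{Andjel} also identified the stationary distributions on $\Z^d$ that are assumed to be translation invariant. Sethuraman \cite{Sethuraman} proved extremality of the product forms in considerable generality. Neither result excludes further stationary distributions. For queues in series, related uniqueness and convergence theorems are due to Anantharam \cite{Anantharam} and to Mountford and Prabhakar \cite{MP}.

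For the symmetric exclusion process, Liggett and Spitzer classified the stationary distributions in terms of harmonic functions, see \cite[Ch.~VIII]{Liggett85}. Their proof uses self-duality, which is not available for the present model. For asymmetric exclusion beyond one dimension, see the partial results in \cite{ABBS,BL}.

Several of our tools come from elsewhere. The use of merging discrepancies to order two systems goes back to Liggett \cite{Liggett76}, and Rezakhanlou \cite{Rez} used coupling with all equilibria to obtain hydrodynamic limits. Our layers are a particle version of the kinetic formulation of conservation laws \cite{LPT}. Proposition~\ref{p:high} is a form of velocity averaging \cite{GLPS}, and related compactness methods were applied to particle systems in \cite{FT}. What we add is an averaging argument that needs neither a spatial scaling limit nor translation invariance, and a way to pass from averages over distant stations to the distribution at fixed stations.

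{\em Organization of the paper.}
Section~\ref{s:model} contains the model and the results. Section~\ref{s:coupling} sets up the coupling. The fluid equations are derived and analyzed in Section~\ref{s:fluid}, and Section~\ref{s:exchange} completes the proofs. Section~\ref{s:conc} lists the cases that remain open. Two auxiliary proofs are in the Appendix.

\section{Model description, notation and key results}\label{s:model}

Let $S$ be a countably infinite set of stations, and let $\eta_u\in\N=\{0,1,\dots\}$ be the number of tokens at station~$u$. Station $u$ releases a token at rate $g(\eta_u)$, and the token joins station $v$ with probability $P(u,v)$. We assume that $g$ is nondecreasing and bounded, with $g(0)=0<g(1)$, and we scale time so that $\lim_k g(k)=1$. Stations with $s$ servers correspond to $g(k)=\min\{k,s\}/s$. The matrix $P$ is doubly stochastic, so all its rows and columns sum to one.

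Define the operators
\[
(Tf)(u)=\sum_v P(v,u)f(v),\qquad A=I-T,\qquad H_m=e^{-mA}.
\]
The matrix $T$ is stochastic and describes a step upstream, and $H_m$ describes a Poisson($m$) number of such steps. The traffic equations read $A\theta=0$. Measures $w$ on $S$ are row vectors, and $\ip{w}{f}=\sum_u w(u)f(u)$. Functions of configurations, such as $g(\eta)$ or the minimum $\eta\wedge\xi$, are taken station by station.

We impose two uniformity conditions on the routing:
\begin{align}
\sigma_m^2:=\sup_u\sum_v H_m(u,v)^2&\to0\quad\text{as }m\to\infty,\tag{A1}\\
\sup_u\sum_v P(v,u)\ind\{P(v,u)<\kappa\}&\to0\quad\text{as }\kappa\downarrow0.\tag{A2}
\end{align}
The next proposition is proved in the Appendix.

\begin{proposition}[Admissible routing]\label{p:examples}
Conditions {\rm(A1)} and {\rm(A2)} hold in each of the following cases.

{\rm(a)} $S$ is a group, $P(u,v)=p(u^{-1}v)$, and the support of $p$ generates $S$ as a group.

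{\rm(b)} The positive entries of $P$ are bounded away from zero, and the undirected graph that they define on $S$ is connected.
\end{proposition}

For $0\leq c<1$ define a distribution on $\N$ by
\[
\nu_c(k)=\frac1{Z(c)}\,\frac{c^k}{g(1)\cdots g(k)},
\]
where $Z(c)$ normalizes, and let $\rho(c)$ be its mean. All moments of $\nu_c$ are finite, $g$ has mean $c$ under $\nu_c$, and $\nu_c$ increases stochastically with $c$. The function $\rho$ is analytic and strictly increasing. Since $Z(c)\geq1/(1-c)$, the distribution $\nu_c$ converges as $c\uparrow1$ to the point mass at $\infty$, which we call $\nu_1$. In particular $\rho$ is unbounded, and hence not affine. For $\theta\in[0,1]^S$ we write $\nu_\theta=\bigotimes_u\nu_{\theta_u}$.

\begin{theorem}[Stationarity implies product form]\label{t:main}
Assume {\rm(A1)} and {\rm(A2)}. A distribution $\mu$ on $\N^S$ is stationary if and only if
\[
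\mu=\int\nu_\theta\,\Gamma(d\theta)
\]
for a probability measure $\Gamma$ on $\{\theta\in[0,1)^S:A\theta=0\}$. The measure $\Gamma$ is unique. The extremal stationary distributions are thus exactly the $\nu_\theta$ with $\theta$ in this set.
\end{theorem}

No invariance or moment assumption is made on $\mu$. On a regular tree of degree at least three, the traffic equations have many nonconstant bounded solutions. On lattices they have none.

\begin{theorem}[Lattices of any dimension]\label{t:lattice}
Let $S=\Z^d$ and $P(u,v)=p(v-u)$, where $p$ is any distribution whose support generates $\Z^d$ as a group. The stationary distributions are exactly the mixtures of the i.i.d.\ laws $\nu_c^{\otimes S}$, $0\leq c<1$. In particular, they are all translation invariant.
\end{theorem}

It is convenient to allow infinite queues. Put $\bar\N=\N\cup\{\infty\}$, with $g(\infty)=1$ and $\infty\pm1=\infty$, and give $\bar\N^S$ the compact product topology.

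\begin{proposition}[Arbitrary initial states]\label{p:cesaro}
Assume {\rm(A1)} and {\rm(A2)}, and start the network from any state in $\N^S$. Every limit point in $\bar\N^S$ of the time-averaged distributions is a mixture of laws $\nu_\theta$ with $\theta\in[0,1]^S$ and $A\theta=0$.
\end{proposition}

The following informal picture may help. A token needs a time of order $n$ to reach a given station from $n$ steps upstream. If the throughput there stays constant for much longer than that, then the station has time to settle into the corresponding product form. The issue is therefore to exclude upstream oscillations with a period of order $n$ or less. A small disturbance of a throughput $c$ takes a time $\rho'(c)$ per step. In an oscillation, the faster levels would catch up with the slower ones. In the coupling with a product-form network, surplus tokens would then meet stations with a deficit. The traffic equations bound the total rate of such meetings along an upstream path, so almost none take place far away.

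\section{Coupling with product-form networks}\label{s:coupling}

\subsection{Construction and traffic equations}

For each pair $(u,v)$, let {\em rings} occur as a Poisson process of rate $P(u,v)$, each with an independent uniform mark $z\in(0,1)$. At a ring with $z\leq g(\eta_u)$, a token departs from $u$ and then arrives at $v$. Each station is touched by rings at rate at most two. The set of stations that can influence a given station, traced back in time, is thus dominated by a Yule process. The construction gives a Feller process on $\bar\N^S$, for which the continuous local functions are a core \cite[Thm.~I.3.9]{Liggett85}. We drive all networks by the same rings. Two networks that start ordered then remain ordered.

We also need a network with {\em token exchange}, with parameters $\ell\geq1$ and $\theta^0\in[0,c]^S$, where $c<1$. In this network each ring is independently {\em lossy} with probability $1/(\ell+1)$, and a token that departs at a lossy ring is discarded. New tokens arrive at $u$ as a Poisson process of rate $\theta^0_u/(\ell+1)$. The traffic equations $(\ell+1)\theta=\ell T\theta+\theta^0$ are solved by $\theta=R_\ell\theta^0$, where $R_\ell$ is the stochastic matrix
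\[
R_\ell=(I+\ell A)^{-1}=\frac1{\ell+1}\sum_{k\geq0}\Big(\frac{\ell}{\ell+1}\Big)^kT^k=\int_0^\infty\frac{e^{-t/\ell}}{\ell}\,e^{-tA}\,dt .
\]

In both kinds of network, $\nu_\theta$ is stationary when $\theta$ solves the traffic equations. This is Jackson's computation. With $e_u$ denoting a single token at $u$, we have $\int g(\eta_u)f(\eta-e_u)\,d\nu_\theta=\theta_u\int f\,d\nu_\theta$. The generator applied to a local function $f$ therefore has mean
\[
\sum_v(\lambda_v-\theta_v)\int\big(f(\eta+e_v)-f(\eta)\big)\,d\nu_\theta,
\]
where $\lambda_v$ is the mean arrival rate at $v$. The traffic equations state that $\lambda_v=\theta_v$.

Now let $\mu$ be any stationary distribution of the closed network on $\bar\N^S$, with throughputs $\varphi(u)=\E g(\eta_u)$. The event $\{\eta_u<\infty\}$ does not change with time. On this event the increment $\eta_u(1)-\eta_u(0)$ is bounded by a Poisson variable. It has mean zero, as is seen by truncating $\eta_u$ and using dominated convergence. On the complementary event $(Ag(\eta))(u)\geq0$. Hence
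\begin{equation}\label{e:traffic}
A\varphi\geq0,\qquad\text{with equality if }\mu(\N^S)=1 .
\end{equation}
All our results will follow from the next statement.

\begin{proposition}[Balanced stationary distributions]\label{p:core}
Assume {\rm(A1)} and {\rm(A2)}. If $\mu$ is stationary on $\bar\N^S$ and $A\varphi=0$, then $\mu$ is a mixture of laws $\nu_\theta$ with $\theta\in[0,1]^S$ and $A\theta=0$.
\end{proposition}

Fix such a $\mu$. Start $\eta$ from $\mu$. For every rational $c\in[0,1)$ start a closed network $\xi^c$ from $\nu_c^{\otimes S}$, in such a way that $\xi^c$ increases with $c$. Any limit point of the time-averaged joint distributions is stationary, and retains the marginals and the ordering. We may therefore assume that $(\eta,(\xi^c)_c)$ and the rings are jointly stationary for $t\in\mathbb R$. The rings after time $t$ are independent of the history $\mathcal F_t$.

\subsection{Mergers}

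Consider $\eta$ together with a second network $\xi$ that has finite queues. Station $u$ has a {\em surplus} if $\eta_u>\xi_u$ and a {\em deficit} if $\eta_u<\xi_u$. A ring is {\em one-sided} if a token departs in exactly one of the two networks. This happens at $u$ at rate $|g(\eta_u)-g(\xi_u)|$, and the departure is from the longer queue. A {\em merger} at $v$ is a one-sided, non-lossy ring whose token joins the strictly shorter of the two queues at~$v$.

If both networks are closed, then $\eta\wedge\xi$ follows the usual rule at each ring, and in addition gains a token at each merger. Let $a^c(v)$ be the mean rate of mergers at $v$ for the pair $(\eta,\xi^c)$. Since $\eta\wedge\xi^c$ is stationary with finite mean, its traffic equations are
\begin{equation}\label{e:merge}
a^c=A\psi^c,\qquad \psi^c=\E g(\eta\wedge\xi^c)\in[0,1]^S .
\end{equation}

Fix a station $o$. For $N\geq1$ define the probability measure
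\[
w_N=R_N^2(o,\cdot)=\sum_{k\geq0}\alpha_{N,k}T^k(o,\cdot),\qquad \alpha_{N,k}=\frac{(k+1)N^k}{(N+1)^{k+2}} .
\]
It samples a station of order $N$ steps upstream of $o$. Comparing coefficients gives the first inequality below, and the second follows from it:
\begin{equation}\label{e:w1}
w_NT\leq(1+1/N)\,w_N,\qquad w_Ne^{-tA}\leq e^{t/N}w_N .
\end{equation}
For $N=Kn$ with $K\geq2$, a comparison of coefficients and \eqref{e:w1} also give
\begin{equation}\label{e:w2}
w_n\leq K^2w_N,\qquad w_nR_N^2=w_NR_n^2\leq(1-1/K)^{-2}w_N\leq4w_N .
\end{equation}

\begin{lemma}[Few mergers far upstream]\label{l:few}
For each $c$, we have $N\ip{w_N}{a^c}\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{e:merge}, the nonnegative series $\sum_k(T^ka^c)(o)$ telescopes and is at most one. Moreover $N\alpha_{N,k}\leq1$, and $N\alpha_{N,k}\to0$ for fixed $k$. Dominated convergence applies.
\end{proof}

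The next lemma says that surpluses and deficits cannot be close together without causing mergers. Its proof is in the Appendix.

\begin{lemma}[Local ordering]\label{l:order}
For each integer $m\geq1$ there is a constant $D_m$, depending only on $m$, $P$ and $g$, with the following property. Let $\xi$ be a closed network or a network with token exchange, with $\sup_u\E\xi_u(t)\leq m$. Let $a(v)$ be the expected number of mergers of $(\eta,\xi)$ at $v$ during $[t,t+1]$, and put
\[
S^+=H_m\ind\{\eta(t)>\xi(t)\},\qquad S^-=H_m\ind\{\eta(t)<\xi(t)\}.
\]
Then every probability measure $w$ with $wT\leq2w$ satisfies
\[
\ip{w}{\E[S^+S^-]}\leq1/m+D_m\ip{w}{a}.
\]
\end{lemma}

We will use this together with the following bound for $f=g(\xi)-g(\eta)$:
\begin{equation}\label{e:plus}
0\leq H_m(f^+)-(H_mf)^+=\min\{H_m(f^+),H_m(f^-)\}\leq\sqrt{S^+S^-}.
\end{equation}

Choose integers $m_n\to\infty$ so slowly that $m_n\leq\sqrt n$ and $D_{m_n}\leq\sqrt n$ for all large $n$. The bound in Lemma~\ref{l:order} then tends to zero whenever $\ip wa=O(1/n)$. From now on $H=H_{m_n}$, and we define the {\em local throughput}
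\[
\Phi(t)=Hg(\eta(t))\in[0,1]^S .
\]
Its dependence on $n$ is suppressed.

\section{Fluid equations for token layers}\label{s:fluid}

In this section $N=Kn$ for a fixed integer $K\geq1$. All $o(1)$ terms refer to $n\to\infty$ with the other parameters fixed.

Let $\mathcal H_N$ be the complex Hilbert space of random functions on $S$ with norm $\|f\|_N^2=\ip{w_N}{\E|f|^2}$ and inner product $(\cdot,\cdot)$. We write $f\approx f'$ if $\|f-f'\|_N\to0$, and identify a stationary process with its value at time zero. The time shifts of the stationary system form a strongly continuous unitary group on $\mathcal H_N$. By Stone's theorem it has the form $U_t=e^{it\Lambda}$ with $\Lambda$ self-adjoint. We denote by $\Pi_J$ the spectral projection of $\Lambda$ on a set $J$ of frequencies~$\omega$.

The operators $T$, $A$ and $H$ act on the station variable only, so they and their adjoints commute with $U_t$. Jensen's inequality and \eqref{e:w1} yield
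\begin{equation}\label{e:norms}
\|T\|\leq(1+1/N)^{1/2},\qquad\|e^{-tA}\|\leq e^{t/(2N)},\qquad\|H\|\leq2 .
\end{equation}
We also use the identity
\begin{equation}\label{e:dirichlet}
2\sum_u(kA)(u)k(u)=\sum_{u,v}P(u,v)\big(k(u)-k(v)\big)^2=:\mathcal D(k)
\end{equation}
for real $k\in\ell^2(S)$, which holds because $P$ is doubly stochastic.

\subsection{A single layer}

Fix rationals $0\leq c<c'<1$, and put
\[
\delta=c'-c,\qquad b=\frac{\rho(c')-\rho(c)}\delta,\qquad\chi(x)=\frac{x\wedge c'-x\wedge c}{\delta},\qquad
p=\ip{w_N}{\mathbb P(c-\delta\leq\Phi\leq c'+\delta)} .
\]

\begin{proposition}[Linear fluid equation]\label{p:layer}
There are $F,Q,s\in\mathcal H_N$, with $F$ in the domain of $\Lambda$, such that
\begin{equation}\label{e:fluid}
i\Lambda F+AQ=s,\qquad Q\approx\chi(\Phi),\qquad Ns\approx0,\qquad\|F-bQ\|_N\leq b\sqrt p+o(1).
\end{equation}
\end{proposition}

Here $F$ is the normalized content of the layer and $Q$ is its throughput. The first relation expresses conservation of tokens. The last one says that a token of the layer spends a time $b$ per station.

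\begin{proof}
The content and the throughput of the layer between $\xi^c$ and $\xi^{c'}$ are
\[
X=\eta\wedge\xi^{c'}-\eta\wedge\xi^c,\qquad Y=g(\eta\wedge\xi^{c'})-g(\eta\wedge\xi^c).
\]

{\em Step 1: local averages.}
By independence across stations and (A1), we have $Hg(\xi^c)\approx c$ and $H\xi^c\approx\rho(c)$. Let $S^\pm_c$ be the quantities of Lemma~\ref{l:order} for $\xi=\xi^c$. Lemmas~\ref{l:few} and~\ref{l:order} give $S_c^+S_c^-\approx0$. Since $g(\eta\wedge\xi^c)=g(\xi^c)-(g(\xi^c)-g(\eta))^+$, it follows from \eqref{e:plus} that $Hg(\eta\wedge\xi^c)\approx\Phi\wedge c$. The same statements hold for $c'$, so
\begin{equation}\label{e:HY}
HY\approx\delta\chi(\Phi).
\end{equation}

We examine $HX$ on three events. On $\{\Phi<c-\delta\}$ we have $\delta\leq S^-_c+|Hg(\xi^c)-c|$, and hence $S_c^+\ind\{\Phi<c-\delta\}\approx0$. Also $0\leq X\leq\xi^{c'}\ind\{\eta>\xi^c\}$, so that $(HX)^2\leq S^+_c\,H\big((\xi^{c'})^2\big)$. As $\xi^{c'}$ has bounded fourth moments, $HX\,\ind\{\Phi<c-\delta\}\approx0$.

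On $\{\Phi>c'+\delta\}$ we apply the same argument to $S^-_{c'}$, using $0\leq\xi^{c'}-\xi^c-X\leq\xi^{c'}\ind\{\eta<\xi^{c'}\}$. It gives $(HX-b\delta)\ind\{\Phi>c'+\delta\}\approx0$. On the remaining event we only use $0\leq HX\leq H(\xi^{c'}-\xi^c)\approx b\delta$. Together,
\begin{equation}\label{e:HX}
\|HX-b\delta\chi(\Phi)\|_N\leq b\delta\sqrt p+o(1).
\end{equation}

{\em Step 2: removing the mergers.}
The median of $\xi^c$, $\eta$ and $\xi^{c'}$ is $\hat\eta=\xi^c+X$. Nondecreasing functions commute with minima and medians. Hence $g(\hat\eta)=g(\xi^c)+Y$, and $\hat\eta$ follows the usual rule at each ring, except that it gains a token at a merger of $(\eta,\xi^{c'})$ and loses one at a merger of $(\eta,\xi^c)$.

Let $\zeta^r(t)$, $t\geq r$, be the closed network started from $\hat\eta(r)$ at time $r$. It stays between $\xi^c$ and $\xi^{c'}$. Put $\Delta=|\hat\eta-\zeta^0|$ and $y=\E|g(\hat\eta)-g(\zeta^0)|\leq\E\Delta$. A ring that is one-sided for $(\hat\eta,\zeta^0)$ lowers $\Delta$ by one at its origin and raises it by at most one at its destination. Each merger changes $\Delta$ by at most one more. By \eqref{e:w1},
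\[
\frac{d}{dt}\ip{w_N}{\E\Delta}\leq\ip{w_N}{-Ay+a^c+a^{c'}}\leq\frac1N\ip{w_N}{\E\Delta}+\frac{\varepsilon_N}N,
\]
where $\varepsilon_N\to0$ by Lemma~\ref{l:few}. Since $\Delta(0)=0$ and $\Delta\leq\xi^{c'}$, we obtain
\begin{equation}\label{e:gronwall}
\ip{w_N}{\E\Delta(t)}\leq\min\{\rho(c'),\varepsilon_Ne^{t/N}\}.
\end{equation}
Define the stationary processes
\[
\bar X(t)=\int_{-\infty}^t\frac{e^{-(t-r)/N}}N\big(\zeta^r(t)-\xi^c(t)\big)dr,\qquad
\bar Y(t)=\int_{-\infty}^t\frac{e^{-(t-r)/N}}N\big(g(\zeta^r(t))-g(\xi^c(t))\big)dr .
\]
By \eqref{e:gronwall}, stationarity and dominated convergence, $\ip{w_N}{\E|X-\bar X|+\E|Y-\bar Y|}\to0$. Both differences are bounded by $\xi^{c'}$, so $\bar X\approx X$ and $\bar Y\approx Y$.

At a ring from $u$ to $v$, the process $\bar X$ transfers an amount in $[0,1]$ from $u$ to $v$. The mean of this amount over the mark is $\bar Y_u$. Therefore
\[
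d\bar X=\Big(-A\bar Y+\frac{X-\bar X}N\Big)dt+dM,
\]
where $M$ is the martingale of compensated transfers.

{\em Step 3: removing the noise.}
Define the stationary process
\[
V(t)=\int_{-\infty}^te^{-(t-r)(A/b+1/N)}H\,dM(r),\qquad\text{so that}\qquad dV=-\Big(\frac Ab+\frac1N\Big)V\,dt+H\,dM .
\]
The sums and integrals converge absolutely, since the expected variation of $M_v$ per unit time is bounded uniformly in~$v$. Fix $u$, and let $k_t$ be row $u$ of $e^{-t(A/b+1/N)}H$. By \eqref{e:dirichlet}, $\frac d{dt}\|k_t\|_{\ell^2}^2\leq-\mathcal D(k_t)/b$. The variance formula for compensated Poisson integrals gives
\[
\E V_u^2\leq\int_0^\infty\mathcal D(k_t)\,dt\leq b\|k_0\|_{\ell^2}^2\leq b\sigma_{m_n}^2 .
\]
Thus $V\approx0$. Finally, set
\[
F=\frac{H\bar X-V}\delta,\qquad Q=\frac{H\bar Y-V/b}\delta,\qquad s=\frac{H(X-\bar X)+V}{\delta N}.
\]
The martingale terms cancel, and $F(t)-F(0)=\int_0^t(s-AQ)(r)\,dr$. This is the first relation in \eqref{e:fluid}. The others follow from \eqref{e:norms}, \eqref{e:HY} and \eqref{e:HX}.
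\end{proof}

\subsection{Fast oscillations}

We now combine many layers. Fix a rational $c_*\in(0,1)$, and divide $[0,c_*]$ into intervals of equal length $\delta$. An index $j$ refers to the objects of Proposition~\ref{p:layer} for the $j$-th interval. Put $b_*=\max_{[0,c_*]}\rho'$, so that $b_j\leq b_*$. Each point lies in at most four of the enlarged intervals, so $\sum_jp_j\leq4$. We therefore have
\begin{equation}\label{e:grid}
\delta\sum_j\chi_j(x)=x\wedge c_*,\qquad\delta\sum_j|\chi_j(x)-\chi_j(x')|^2\leq|x-x'|,\qquad\delta\sum_j\sqrt{p_j}\leq2\sqrt\delta .
\end{equation}

\begin{proposition}[No fast oscillations]\label{p:high}
There is a function $h$, with $h(x)\to0$ as $x\to\infty$, such that for all $K\geq1$ and $x>0$,
\[
\limsup_{n\to\infty}\|\Pi_{\{|\omega|>x/N\}}\Phi\|_N\leq h(x).
\]
\end{proposition}

\begin{proof}
Let $\Pi=\Pi_{(x/N,\infty)}$. On the range of $\Pi$ define the bounded operators
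\[
W=i\Lambda^{-1}(A+1/N),\qquad B=\frac{W-W^*}{2i}=\Lambda^{-1}\Big(\frac{A+A^*}2+\frac1N\Big).
\]
By \eqref{e:norms}, $B$ is a product of two commuting nonnegative operators, so $B\geq0$.

Put $q_j=\Pi Q_j$, and note that $\|q_j\|_N\leq1+o(1)$. Applying $i\Lambda^{-1}\Pi$ to the fluid equation gives
\[
Wq_j=b_jq_j+r_j,\qquad r_j=\Pi(F_j-b_jQ_j)+i\Lambda^{-1}\Pi(s_j+Q_j/N).
\]
By \eqref{e:fluid}, $\|r_j\|_N\leq\gamma_j+o(1)$, where $\gamma_j=b_*\sqrt{p_j}+1/x$. Since $b_j$ is real,
\[
(Bq_j,q_j)=\operatorname{Im}(r_j,q_j)\leq\gamma_j+o(1).
\]
For two layers $j$ and $k$, expanding $(Wq_j,q_k)-(q_j,Wq_k)$ yields
\[
(b_j-b_k)(q_j,q_k)=2i(Bq_j,q_k)-(r_j,q_k)+(q_j,r_k).
\]
By the Cauchy--Schwarz inequality for the form of $B$, the modulus of the right side is at most
$2\sqrt{\gamma_j\gamma_k}+\gamma_j+\gamma_k+o(1)\leq2(\gamma_j+\gamma_k)+o(1)$.

The negative frequencies are treated in the same way, with $-B$ in place of $B$. With $J=\{|\omega|>x/N\}$ we conclude that
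\begin{equation}\label{e:orth}
|b_j-b_k|\,\big|\big(\Pi_J\chi_j(\Phi),\Pi_J\chi_k(\Phi)\big)\big|\leq4(\gamma_j+\gamma_k)+o(1).
\end{equation}

Now expand $\|\Pi_J(\Phi\wedge c_*)\|_N^2$ by means of \eqref{e:grid}. Use \eqref{e:orth} for the pairs with $|b_j-b_k|>x^{-1/2}$, and bound the other inner products by one. This gives
\[
\limsup_n\|\Pi_J(\Phi\wedge c_*)\|_N^2\leq\delta^2\#\{(j,k):|b_j-b_k|\leq x^{-1/2}\}+8\sqrt x\,\big(2b_*\sqrt\delta+1/x\big).
\]
Let $\delta\downarrow0$, using the uniform continuity of $\rho'$ on $[0,c_*]$. Then let $c_*\uparrow1$, using $|\Phi-\Phi\wedge c_*|\leq1-c_*$. The claimed bound follows with
\[
h(x)^2=\operatorname{Leb}\big\{(c,c')\in[0,1)^2:|\rho'(c)-\rho'(c')|\leq2x^{-1/2}\big\}+8x^{-1/2}.
\]
The function $\rho'$ is analytic and not constant, so its level sets are countable. Hence $h(x)\to0$.
\end{proof}

\subsection{Slower oscillations}

Proposition~\ref{p:high} says that the throughput $n$ steps upstream is almost constant over periods much shorter than $n$. We need this for periods much longer than $n$. The remaining oscillations will be traced further upstream, where they count as fast.

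\begin{proposition}[Almost constant throughput]\label{p:static}
For every $t_0>0$,
\[
\lim_{n\to\infty}\ \sup_{0\leq t\leq t_0n}\|\Phi(t)-\Phi(0)\|_n=0 .
\]
\end{proposition}

\begin{proof}
Fix $L>1$, and let $\Pi=\Pi_J$ with $J=\{1/(Ln)<|\omega|\leq L/n\}$. We claim that
\begin{equation}\label{e:band}
\|\Pi\Phi\|_n\to0 .
\end{equation}
This suffices. Indeed, split the frequencies into three ranges, and use $|e^{i\omega t}-1|\leq\min\{2,|\omega t|\}$ and Proposition~\ref{p:high} with $K=1$. The upper limit in the statement is then at most $t_0/L+2h(L)$, and $L$ is arbitrary.

To prove \eqref{e:band}, take $K\geq2$ and apply Proposition~\ref{p:layer} with $N=Kn$. With $q_j=\Pi Q_j$, the fluid equation becomes
\[
N(ib_j\Lambda+A)q_j=z_j,\qquad z_j=N\Pi s_j-iN\Lambda\Pi(F_j-b_jQ_j),
\]
and $\|z_j\|_N\leq KLb_*\sqrt{p_j}+o(1)$. The inverse of $I+N(ib_j\Lambda+A)$ is
\[
G_j=\int_0^\infty\frac{e^{-t/N}}N\,U_{-b_jt}\,e^{-tA}\,dt ,
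\]
which has norm at most two on $\mathcal H_N$ by \eqref{e:norms}. Thus $q_j=G_jq_j+G_jz_j$, and iterating once gives
\[
q_j=G_j^2q_j+(G_j+G_j^2)z_j .
\]
By Jensen's inequality and stationarity, $\E|G_jf|^2\leq R_N\E|f|^2$ at every station. The second bound in \eqref{e:w2} then gives $\|G_j^2q_j\|_n\leq2\|q_j\|_N$. The first bound in \eqref{e:w2} gives $\|\cdot\|_n\leq K\|\cdot\|_N$. Consequently,
\[
\|\Pi\chi_j(\Phi)\|_n\leq2\|\Pi\chi_j(\Phi)\|_N+6K^2Lb_*\sqrt{p_j}+o(1).
\]
We multiply by $\delta$ and sum over $j$. By \eqref{e:grid},
\begin{equation}\label{e:transport}
\|\Pi(\Phi\wedge c_*)\|_n\leq2\Big(\delta\sum_j\|\Pi\chi_j(\Phi)\|_N^2\Big)^{1/2}+12K^2Lb_*\sqrt\delta+o(1).
\end{equation}

For $\omega\in J$, the average of $|e^{i\omega t}-1|^2$ over $t\in[0,2Ln]$ is at least one. Hence $\|\Pi f\|_N^2$ is at most the average of $\|U_tf-f\|_N^2$ over this interval. Using \eqref{e:grid}, and then Proposition~\ref{p:high} with $x=\sqrt K$, we find
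\[
\delta\sum_j\|\Pi\chi_j(\Phi)\|_N^2\leq\sup_{0\leq t\leq2Ln}\|\Phi(t)-\Phi(0)\|_N\leq\frac{2L}{\sqrt K}+2h(\sqrt K)+o(1).
\]
Insert this in \eqref{e:transport}, and let $n\to\infty$, $\delta\downarrow0$, $K\to\infty$ and $c_*\uparrow1$, in that order. This proves \eqref{e:band}.
\end{proof}

\section{Comparison with a token exchange network}\label{s:exchange}

We now construct a product-form network that tracks $\eta$. Fix a rational $c\in(0,1)$ and an integer $K\geq1$, and put
\[
\bar\rho=\rho(c),\qquad\ell=Kn,\qquad\tau=K^2n .
\]

\subsection{Choice of the exchange rates}

Define $\mathcal F_0$-measurable elements of $[0,c]^S$ by
\[
\theta^0=\frac c\tau\int_0^\tau\E\big[g(\eta(t)\wedge\xi^c(t))\mid\mathcal F_0\big]\,dt,\qquad\theta=R_\ell\theta^0 .
\]
We record three properties of $\theta$.

First, $\ell A\theta=\theta^0-\theta$, so $\theta$ almost solves the closed traffic equations:
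\begin{equation}\label{e:harm}
|A\theta|\leq1/\ell .
\end{equation}

Second, $\theta$ is not much smaller than $\varphi$ on average. Since $x\wedge x'\geq x+x'-1$ on $[0,1]^2$, we have $\E\theta^0\geq c(\varphi+c-1)\geq\varphi-2(1-c)$. As $A\varphi=0$, applying $R_\ell$ gives
\begin{equation}\label{e:mean}
\E\theta\geq\varphi-2(1-c).
\end{equation}

Third, $\theta$ is not much larger than the local throughput far upstream. Mergers only add tokens to $\eta\wedge\xi^c$, so its balance over $[0,\tau]$ yields $-A\theta^0\leq\E[\xi^c(\tau)\mid\mathcal F_0]/\tau$. Because $\theta-\theta^0=-\ell R_\ell A\theta^0$, it follows that $\E(\theta-\theta^0)^+\leq\bar\rho/K$ at every station. Furthermore,
\[
H\theta^0\leq\frac1\tau\int_0^\tau\E[\Phi(t)\mid\mathcal F_0]\,dt ,
\]
and $\Phi(0)$ is $\mathcal F_0$-measurable. Proposition~\ref{p:static} with $t_0=K^2$ now shows that
\begin{equation}\label{e:below}
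\sup_{0\leq t\leq\ell}\ip{w_n}{\E(H\theta-\Phi(t))^+}\leq\bar\rho/K+o(1).
\end{equation}

\subsection{Vanishing discrepancies}

Let $\xi(t)$, $t\geq0$, be the network with token exchange with parameters $\ell$ and $\theta^0$. Given $\mathcal F_0$, we draw its initial state from $\nu_\theta$, independently of the future rings. Then $\xi(t)$ has conditional distribution $\nu_\theta$ for every $t\geq0$. In particular $\E\xi_u(t)\leq\bar\rho$ and
\begin{equation}\label{e:lln}
\|Hg(\xi(t))-H\theta\|_n\leq\sigma_{m_n}.
\end{equation}

Define the mean throughput of deficits by
\[
y(u)=\frac1\ell\int_0^\ell\E\big(g(\xi_u(t))-g(\eta_u(t))\big)^+dt .
\]
Let $a(u)$ be the mean rate of mergers of $(\eta,\xi)$ at $u$ over the same period.

Call a ring a $\xi$-ring if a token departs in $\xi$ but not in $\eta$. The increase of $(\xi_u-\eta_u)^+$ over $[0,\ell]$ is at most the number of $\xi$-rings into $u$ plus the number of external arrivals at $u$, minus the number of $\xi$-rings out of $u$ and the number of mergers at $u$. The initial value has mean at most $\bar\rho$, and the final value is nonnegative. Taking expectations gives the traffic inequality
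\begin{equation}\label{e:deficit}
Ay+a\leq(1+\bar\rho)/\ell .
\end{equation}

By \eqref{e:deficit} and \eqref{e:w1}, $\ip{w_n}a\leq(1+\bar\rho)/\ell+1/n$. We average Lemma~\ref{l:order} over $t\in[0,\ell]$, where the period $[\ell,\ell+1]$ adds at most $1/\ell$ to the merger rate. The time average of $\ip{w_n}{\E[S^+S^-]}$ therefore tends to zero. Combining this with \eqref{e:plus}, \eqref{e:below} and \eqref{e:lln}, we obtain
\[
\ip{w_n}{Hy}\leq\bar\rho/K+o(1).
\]

The traffic inequality carries this bound downstream. We have $y-R_ny=nR_nAy$ and $y-Hy=\int_0^{m_n}e^{-tA}Ay\,dt$. Applying the first identity twice and the second once, and using \eqref{e:deficit}, gives
\[
y(o)\leq\ip{w_n}{Hy}+(2n+m_n)(1+\bar\rho)/\ell .
\]
The construction of $\xi$ does not involve the station $o$, which was arbitrary. Hence
\begin{equation}\label{e:y}
\limsup_{n\to\infty}y(u)\leq(2+3\bar\rho)/K\qquad\text{for every }u\in S .
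\end{equation}

By \eqref{e:mean}, the mean rate of one-sided rings at $u$ satisfies
\[
\frac1\ell\int_0^\ell\E|g(\xi_u(t))-g(\eta_u(t))|\,dt=2y(u)+\varphi(u)-\E\theta_u\leq2y(u)+2(1-c).
\]
Suppose that $\eta_u(t)\neq\xi_u(t)$ and $\eta_u(t)\wedge\xi_u(t)\leq L$. Condition (A1) implies $P(u,u)<1$. So, with conditional probability at least some $\kappa_{u,L}>0$, the only events touching $u$ during $[t,t+1]$ are $L+1$ rings from $u$ to other stations with marks at most $g(1)$. One of these rings is one-sided. It follows that
\begin{equation}\label{e:agree}
\frac1\ell\int_0^\ell\mathbb P\big(\eta_u(t)\neq\xi_u(t),\ \eta_u(t)\wedge\xi_u(t)\leq L\big)\,dt\leq\frac{2y(u)+2(1-c)+1/\ell}{\kappa_{u,L}},
\end{equation}
where $\kappa_{u,L}$ does not depend on $n$, $K$ or $c$.

\subsection{Completion of the proofs}

\begin{proof}[Proof of Proposition~\ref{p:core}]
By \eqref{e:y} and a diagonal choice, there is a sequence of parameters $(c,K,n)$ along which $c\to1$, $\ell\to\infty$ and $y(u)\to0$ for every $u$. Observe both networks at an independent uniform time in $[0,\ell]$. Then $\eta$ has distribution $\mu$, and $\xi$ has distribution $\E\nu_\theta$. Two queues that both exceed a large $L$ are close in $\bar\N$. Hence \eqref{e:agree} shows that $\E\nu_\theta\to\mu$ weakly on $\bar\N^S$.

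Along a subsequence, the distribution of $\theta$ converges to a probability measure $\Gamma$ on the compact space $[0,1]^S$. The maps $\theta\mapsto\nu_\theta$ and $\theta\mapsto(A\theta)(u)$ are continuous on this space. Thus $\mu=\int\nu_\theta\,\Gamma(d\theta)$, and \eqref{e:harm} shows that $A\theta=0$ for $\Gamma$-almost every $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Sufficiency was shown in Section~\ref{s:coupling}. If $\mu$ is stationary on $\N^S$, then Proposition~\ref{p:core} applies by \eqref{e:traffic}. All queues are finite, so $\Gamma$-almost surely $\theta_u<1$ for all $u$.

If $A\theta=0$, then under $\nu_\theta$ the variable $(H_mg(\eta))(u)$ has mean $\theta_u$ and variance at most $\sigma_m^2$. So $\Gamma$ is the limiting distribution of $H_mg(\eta)$ under $\mu$, which proves uniqueness. The map from $\Gamma$ to $\mu$ is therefore an affine bijection, and the extremal distributions correspond to the point masses.
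\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lattice}]
Theorem~\ref{t:main} applies by Proposition~\ref{p:examples}(a). The Choquet--Deny theorem \cite{CD} states that, if the steps of a random walk generate a countable abelian group, then its bounded harmonic functions are constant. Applied to $T$, it shows that every admissible $\theta$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cesaro}]
A limit point $\mu$ is stationary by the Feller property. Along the corresponding sequence of times, its throughputs satisfy
\[
(A\varphi)(u)=\lim\frac{\eta_u(0)-\E\eta_u(t)}t\leq0 .
\]
Together with \eqref{e:traffic} this gives $A\varphi=0$, and Proposition~\ref{p:core} applies.
\end{proof}

\section{Conclusion}\label{s:conc}

For infinite closed networks with bounded nondecreasing service rates, and with routing that satisfies (A1) and (A2), the solutions of the traffic equations account for all stationary distributions. For such rates this completes Andjel's classification for random walks on $\Z^d$. It also covers nonamenable networks, where spatially varying throughputs occur.

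Three cases are not covered. With unbounded service rates the throughput may grow without limit upstream, so that the layers between homogeneous networks need not contain most of the tokens. With routing that is not doubly stochastic, or with unequal stations, the slowest stations become bottlenecks \cite{AFGL,BBL} and the speed of a layer depends on its position. With nonmonotone service rates the coupling does not preserve order. Each of these would need an additional argument.

\appendix

\subsection{Proof of Proposition~\ref{p:examples}}

(a) Condition (A2) holds because $\sum_xp(x)\ind\{p(x)<\kappa\}\to0$. By invariance, it suffices to verify (A1) for one row. The map $k\mapsto kT$ is a contraction of $\ell^2(S)$. If $\pi_j$ are the Poisson($m$) probabilities, with $\pi_{-1}=0$, then
\[
\|kAH_m\|_{\ell^2}\leq\|k\|_{\ell^2}\sum_{j\geq0}|\pi_j-\pi_{j-1}|\to0 .
\]
A vector $k'$ orthogonal to all vectors $kA$ has $\mathcal D(k')=0$ by \eqref{e:dirichlet}. It is then constant on the infinite set $S$, and hence zero. So the vectors $kA$ are dense, and $kH_m\to0$ for all $k\in\ell^2(S)$.

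(b) Let $\kappa>0$ be a lower bound for the positive entries. Condition (A2) is immediate. Put $k_t=H_t(u,\cdot)$ and $f(t)=\|k_t\|_{\ell^2}^2$, so that $f'=-\mathcal D(k_t)$. Since $k_t$ is a probability vector, some station has mass at least $f$. Follow an infinite self-avoiding path from that station, which exists because the graph is infinite, connected and of bounded degree. Within $2/f$ steps the path meets a station of mass at most $f/2$. The Cauchy--Schwarz inequality gives $\mathcal D(k_t)\geq\kappa f^3/8$. Hence $f(t)\leq2/\sqrt{\kappa t}$, uniformly in $u$. \qed

\subsection{Proof of Lemma~\ref{l:order}}

Fix $u$. Run two independent $T$-chains from $u$, each for a Poisson($m$) number of steps, independently of the networks. Then $\E[S^+(u)S^-(u)]$ is the probability that, at time $t$, the first endpoint has a surplus and the second has a deficit.

By (A2), there are $k$ and $\kappa>0$, not depending on $u$, such that the following holds with probability at least $1-1/(2m)$: both paths have at most $k$ steps, and every step has transition probability at least $\kappa$. Put $L=2m^2(2k+1)$. By Markov's inequality, at a further cost of $1/(2m)$ we may also require that $\xi(t)$ has at most $L$ tokens in total on the two paths.

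Suppose that all this holds, and that the endpoints have a surplus and a deficit, respectively. We list rings that force a merger. They are all non-lossy and have marks at most $g(1)$, so each moves a token in every network whose queue at the origin of the ring is nonempty.

Erase the loops of both paths. Starting at the first endpoint, ring the edge leading toward $u$ until a ring is one-sided. This takes at most $L+1$ rings, and only the last one changes $\eta-\xi$. That ring is either a merger or leaves a surplus at the next station. Continue in this way until a merger has occurred or $u$ has a surplus. If no merger has occurred, the second endpoint still has its deficit. Move that deficit toward $u$ along the second path in the same way. A merger occurs at the latest when it reaches $u$.

The list has at most $2k(L+1)$ rings, each of rate at least $\kappa g(1)/2$. The total rate of events touching the stations on the paths is at most $3(2k+1)$. So, with conditional probability at least some $\beta_m>0$, the events touching these stations during $[t,t+1]$ are exactly the listed rings, in the listed order.

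The expected number of mergers at the stations visited in the first $k$ steps of the two chains is at most $2\sum_{j=0}^k(T^ja)(u)$. Therefore
\[
\E[S^+(u)S^-(u)]\leq\frac1m+\frac2{\beta_m}\sum_{j=0}^k(T^ja)(u).
\]
Integrating against $w$ and using $wT^j\leq2^jw$ proves the lemma with $D_m=2^{k+2}/\beta_m$. \qed

\end{document}
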